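\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{proposition}{section}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{rem*}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\B}{\mathbb B}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Jj}{\mathcal J}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Qq}{\mathcal Q}
\newcommand{\bfh}{\mathbf h}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
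\DeclareMathOperator{\adj}{adj}

\title[Localization of planar random band matrices]{Localization of two-dimensional random band matrices at every band width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider real symmetric finite-hopping operators with independent Gaussian entries and a translation invariant law. In dimension two we prove exponential dynamical localization at all energies, with no condition on the range of the hopping or the strength of the disorder. In particular, the spectrum is almost surely pure point. This covers real Gaussian band matrices of every band width, the real Wegner orbital model with any number of orbitals, and the Anderson model with arbitrarily weak Gaussian site and bond disorder. In every dimension we show that the regularized Kubo conductivity stays bounded. The main tool is an approximate Cauchy averaging formula, obtained by rescaling single rows of the matrix.
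\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a strip of fixed width, the absolutely continuous (a.c.) spectrum of an ergodic operator and its multiplicity can be read off from transfer matrices \cite{KS}. Sadel \cite{Sa} carried transfer matrices over to general finite-hopping operators. Berm\'udez-C\'ardenas, Sadel and Taarabt \cite{BST} then used them to bound the a.c. multiplicity from below, with a view to random operators in higher dimensions. The underlying question is which random operators have extended states at all. Scaling theory \cite{AALR} places the threshold at dimension two: a real symmetric operator in the plane with homogeneous short-range disorder should be localized at every energy.

Besides the Anderson model, the standard test cases for this prediction are random band matrices \cite{FM,Bo} and Wegner's orbital model \cite{We}. For band width $W$, the expected localization length in the bulk is of order $W^2$ for $d=1$ and exponential in $W^2$ for $d=2$. The one-dimensional case is now well understood \cite{Sch,PSSS,CPSS,Dr,YY}. For $d=2$, localization is known at strong disorder and at extreme energies \cite{AM,PSSS}, while bulk eigenvectors are delocalized on tori of size polynomial in $W$ \cite{DYYY}. For the related supersymmetric hyperbolic sigma model there are power-law bounds \cite{KP,Sab}. To our knowledge, even the absence of a.c. spectrum has been open for planar band matrices of large fixed width.

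A recent manuscript of OpenAI \cite{OAI} presents a proof of pure point spectrum for the planar Anderson model with uniformly distributed site potentials. It attaches absorbing channels to the system and studies a Dirichlet energy of the scattering matrix. This energy decreases on average when an absorber is replaced by a real Cauchy variable. Since the uniform law has no Cauchy tails, approximate Cauchy variables are manufactured there from a hierarchy of rare resonant cells.

Here we prove localization at all energies for a general class of planar Gaussian operators that includes band matrices and the orbital model. The new observation is that random hopping supplies the missing tails. A large diagonal entry is equivalent, by a diagonal congruence, to an entry of order one in a row with small hopping, and such rows have only polynomially small probability. We can therefore absorb at every site and lower the absorption continuously, adjusting the law of the matrix as we go. The error in the energy is relative and summable over scales. No resonant cells are needed.

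Several ideas come from \cite{OAI}. These are the energy itself, the one-site identity in Proposition~\ref{p:id}, the removal of many absorbers by a common real shift, and the overall plan. That plan is to bound the energy of affine data, to show that it vanishes by combining a first variation, a logarithmic cutoff and an analytic test function, and then to pass to fractional moments. We prove everything that we need of this, and no result of \cite{OAI} is assumed. Exact Cauchy averaging goes back to Lloyd \cite{Ll}, and our last step follows \cite{ASFH,Ai}.

\subsection{Some conventions and notation}

Let $\G=\Z^d\times\{1,\dots,n\}$ and $\G_L=(\Z/L\Z)^d\times\{1,\dots,n\}$. The spatial coordinates of a site $x$ are $x_1,\dots,x_d$. By $|x-y|$ we mean the maximum distance between spatial coordinates, taken periodically on $\G_L$, and $\B_\ell=\{x:|x|\le\ell\}$.

Functions of the site are identified with diagonal matrices. We write $\|\cdot\|$ for the Euclidean and operator norms and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. The constants $C,c>0$ depend on the model and on a bounded interval containing the energy, but never on $L$. The symbol $O(\eta^\infty)$ means $O(\eta^m)$ for every $m$.

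\subsection{The basic setup}

Let $H=(H_{xy})_{x,y\in\G}$ be real symmetric. Its entries are Gaussian and independent up to symmetry, and its law is invariant under translations by $\Z^d$. The means are arbitrary, subject to the following.

\medskip
\noindent{\bf Assumptions:}\\
{\bf (A1):} There is $W\ge1$ such that $H_{xy}=0$ for $|x-y|>W$.\\
{\bf (A2):} Every diagonal entry has positive variance. Every off-diagonal entry either has positive variance or vanishes identically.
\medskip

We write $x\sim y$ if $x\ne y$ and $H_{xy}$ has positive variance. Let $k$ bound the number of neighbors of a site, and put
\[
\Nn_x=\{x\}\cup\{y:y\sim x\},\qquad \|\nabla f\|^2=\sum_{x\sim y}|f_x-f_y|^2 .
\]
Almost surely the entries in $\B_\ell$ are $O(\sqrt{\log\ell})$, so $H$ is essentially self-adjoint on finitely supported vectors by Carleman's criterion. For $L>2W$ let $H_L$ be the matrix on $\G_L$ with the same local law. Under the natural coupling, $H_L\to H$ in the strong resolvent sense.

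The spectral measures $\mu_{xy}$ are defined by $\int\varphi\,d\mu_{xy}=\langle\delta_x,\varphi(H)\delta_y\rangle$, and $|\mu_{xy}|$ denotes the total variation measure.

\subsection{Scattering matrices}

In this subsection and in the proofs we fix an energy $E$ and write $H$ for $H_L-E$, which again satisfies (A1) and (A2). A \emph{profile} is a function $\alpha\ge0$ of the site. Set
\[
G=(H-i\alpha)^{-1},\qquad S=1+2i\sqrt\alpha\,G\sqrt\alpha .
\]
The inverse exists almost surely, and always if $\alpha>0$. The matrix $G$ is symmetric and
\begin{equation}\label{ward}
\im G=G^*\alpha G=G\alpha G^* .
\end{equation}
Hence $S$ is symmetric and unitary, and $\|\sqrt\alpha\,G\sqrt\alpha\|\le1$. For every positive diagonal matrix $D$,
\begin{equation}\label{gauge}
S(DHD,\,D^2\alpha)=S(H,\alpha).
\end{equation}

For $\alpha>0$ and a real function $f$ define
\begin{gather*}
\Mm_x(f)=\sum_y\alpha_y|G_{xy}|^2(f_y-f_x)^2,\qquad
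\Qq(f)=\sum_x\alpha_x\Mm_x(f)=\tfrac14\|[f,S]\|_2^2,\\
\Bb_x(f)=\frac{1}{\im G_{xx}}\Big(\sum_y\alpha_y|G_{xy}|^2(f_y-f_x)\Big)^2\le\Mm_x(f).
\end{gather*}
We call $\Qq(f)$ the \emph{Dirichlet energy} of $f$ and write $\Qq(f,f')$ for the associated bilinear form.

Now single out a site $x$. Put $v=H_{xx}$, $u=v-i\alpha_x$ and $\bfh=(H_{xy})_{y\sim x}$. A superscript $(x)$ refers to the system with $x$ deleted. With $q=G^{(x)}\bfh$ and $\zeta=\bfh^\top q$, the Schur complement formula gives, for $y,y'\ne x$,
\begin{equation}\label{schur}
g:=G_{xx}=\frac1{u-\zeta},\qquad G_{xy}=-gq_y,\qquad G_{yy'}=G^{(x)}_{yy'}+gq_yq_{y'} .
\end{equation}
The quantities
\begin{gather*}
\im\zeta=\sum_{y\ne x}\alpha_y|q_y|^2,\qquad b(f)=\sum_{y\ne x}\alpha_y|q_y|^2(f_y-f_x),\\
e(f)=\sum_{y\ne x}\alpha_y|q_y|^2(f_y-f_x)^2
\end{gather*}
do not depend on $u$. We have $\Mm_x=e|g|^2$ and $\Bb_x=b^2|g|^2/(\alpha_x+\im\zeta)$. For vector-valued $f$, the quantities $e$, $\Mm_x$ and $\Qq$ are summed over the components.

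\begin{proposition}[cf.\ \cite{OAI}]\label{p:id}
There is a number $N$, independent of $u$ and with $|N|\le e(f)$, such that
\begin{equation}\label{id}
\Qq(f)=\Qq^{(x)}(f)+2\im(gN)-2b(f)^2|g|^2 .
\end{equation}
In particular, $\Qq(f)$ is superharmonic in $u$ on the lower half plane, and Lipschitz in $g$ with constant $6e(f)$.
\end{proposition}

\begin{proof}
We may assume $f_x=0$. Inserting \eqref{schur} and using $\im g=(\alpha_x+\im\zeta)|g|^2$, we obtain
\begin{gather*}
\Qq=\Qq^{(x)}+2\re(gN_1)+2e\im g-2b^2|g|^2,\\
N_1=\sum_{y,y'\ne x}\alpha_y\alpha_{y'}\overline{G^{(x)}_{yy'}}\,q_yq_{y'}(f_y-f_{y'})^2 .
\end{gather*}
By \eqref{ward}, $\overline{G^{(x)}}\alpha q=(q-\bar q)/2i$. Expanding the square therefore gives $N_1=ie-iN$, where $N=\xi^\top\overline{S^{(x)}}\xi$ and $\xi=\sqrt\alpha fq$. This proves \eqref{id}, and $|N|\le\|\xi\|^2=e$. The Lipschitz bound follows from $b^2\le e\im\zeta$ and $|g|\im\zeta\le1$.
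\end{proof}

\subsection{Main Results}

\begin{theorem}\label{T1}
Let $d=2$ and assume {\rm(A1)} and {\rm(A2)}. For every bounded interval $I$ there are $C,c>0$ such that
\begin{equation}\label{main}
\EE\,|\mu_{xy}|(I)\le Ce^{-c|x-y|}\qquad\text{for all }x,y .
\end{equation}
The same bound holds for $H_L$, uniformly in $L$. Almost surely, $H$ has pure point spectrum and an orthonormal basis of exponentially decaying eigenfunctions.
\end{theorem}

Since $|\mu_{xy}|(I)$ bounds $\sup_t|\langle\delta_x,e^{-itH}1_I(H)\delta_y\rangle|$, this is dynamical localization. In the language of \cite{BST}, the spectral measure at every root matrix is a point measure, and the a.c. multiplicity is zero at all energies.

The first part of the proof works in any dimension. It shows that the mean square displacement at time $1/\eta$, resolved in energy, is at most $C/\eta$.

\begin{theorem}\label{T2}
Let $d\ge1$ and assume {\rm(A1)} and {\rm(A2)}. For every bounded interval $I$ and every site $x$,
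\[
\sup_{E\in I}\ \sup_{0<\eta\le1}\ \eta^2\sum_y|x-y|^2\,\EE\big|(H-E-i\eta)^{-1}_{xy}\big|^2<\infty .
\]
\end{theorem}

\begin{rem*}
We do not obtain the predicted size of the localization length. Assumption (A2) excludes nonzero deterministic hopping, so the Anderson model with site disorder alone is not covered. Proposition~\ref{p:id} uses the symmetry of $G$, so complex Hermitian matrices are not covered either.
\end{rem*}

Section~\ref{s:app} lists the main examples. Section~\ref{s:av} develops the averaging formula and proves Theorem~\ref{T2}. In Section~\ref{s:van} we show that the conductivity vanishes when $d=2$, and Section~\ref{s:loc} deduces Theorem~\ref{T1}. The appendix collects resolvent estimates.

\section{Applications}\label{s:app}

The following planar models satisfy (A1) and (A2).

\begin{enumerate}[(i)]
\item \emph{Random band matrices.} Here $n=1$, and $H_{xy}$ is centered with variance $(1+\delta_{xy})(2W+1)^{-2}$ for $|x-y|\le W$ and zero otherwise. Any other finitely supported variance profile with positive diagonal is allowed as well.
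\item \emph{The real Wegner orbital model.} Each point of $\Z^2$ carries an $n\times n$ GOE block. Each nearest neighbor edge carries $\lambda$ times an $n\times n$ block of independent real centered Gaussians of variance $1/n$.
\item \emph{The Anderson model with site and bond disorder.} Here $n=1$, $H_{xx}=\lambda\omega_x$, and $H_{xy}=-1+\lambda'\omega_{xy}$ on nearest neighbor edges, with independent standard Gaussians $\omega$.
\end{enumerate}

\begin{theorem}\label{T3}
For all $W,n\ge1$ and $\lambda,\lambda'>0$, each of these operators has pure point spectrum almost surely. Let $(E_j,\varphi_j)$ be the normalized eigenpairs of the same model on the torus of side $L$. For every bounded interval $I$,
\[
\EE\sum_{E_j\in I}|\varphi_j(x)\varphi_j(y)|\le Ce^{-c|x-y|},
\]
with $C,c>0$ independent of $L$.
\end{theorem}

This is a special case of Theorem~\ref{T1}. Indeed, the spectrum of $H_L$ is almost surely simple, so the sum equals $|\mu_{xy}|(I)$.

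\section{Approximate Cauchy averaging}\label{s:av}

In this section $d$ is arbitrary and we work on $\G_L$. Fix a site $x$. Let $\rho$ be the density of $v$, and let $p$ be the density of $\bfh\in\R^{k_x}$, where $k_x\le k$. The generator of the Cauchy semigroup is
\[
\Lambda\rho(v)=\mathrm{p.v.}\!\int\frac{\rho(v+t)-\rho(v)}{\pi t^2}\,dt .
\]
We have $|\Lambda\rho(v)|\le C(1+v^2)^{-1}$ and $\int\Lambda\rho=0$. For a bounded smooth function $\Phi$ of $u=v-i\alpha_x$ put
\[
\Ll_x\Phi=\int\big(\Phi\,\Lambda\rho-\rho\,\partial_{\alpha_x}\Phi\big)\,dv .
\]
If $\Phi$ is subharmonic in the lower half plane, then $\Phi(\cdot-i\alpha_x)\le P_s*\Phi(\cdot-i(\alpha_x-s))$, where $P_s$ is the Poisson kernel. Integrating against $\rho$ and differentiating at $s=0$ gives $\Ll_x\Phi\ge0$.

In particular, $\Ll_x$ annihilates bounded harmonic functions. Since $|g|^2=\im g/(\alpha_x+\im\zeta)$, we get
\begin{equation}\label{LQ}
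\begin{gathered}
\Ll_x\big(|b(f)b(f')|\,|g|^2\big)=\int\rho\,\sqrt{\Bb_x(f)\Bb_x(f')}\,dv,\\
\Ll_x\Qq(f)=-2\int\rho\,\Bb_x(f)\,dv .
\end{gathered}
\end{equation}
Thus the Dirichlet energy decreases if absorption is traded for Cauchy noise. We now construct laws along which this trade holds approximately and which tend to the Gaussian law $\PP$ as the absorption vanishes.

\subsection{The modified laws}

For $T\ge1$ define
\[
\nu_T=1_{[-T,T]}\,\Lambda\rho+\tfrac12\,1_{[-1,1]}\int_{|v|>T}\Lambda\rho,\qquad
\gamma_x^T(\bfh,v)=T^{k_x/2+1}\,\frac{p(\sqrt T\bfh)\,\nu_T(Tv)}{p(\bfh)\,\rho(v)} .
\]
For $\lambda\ge1$ and real $h,m$ one has $(\lambda h-m)^2-(h-m)^2\ge-m^2$. Therefore
\begin{equation}\label{pscale}
p(\sqrt T\bfh)\le Cp(\bfh).
\end{equation}
Since $\gamma^T_x$ vanishes for $|v|>1$, it follows that $|\gamma_x^T|\le CT^{k/2+1}$. Moreover, $\int\gamma_x^T\rho\,dv=0$ for every $\bfh$. Put
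\[
a=\frac1{5k+30},\qquad T(s)=s^{-a},\qquad \Gamma_x=\int_0^{\alpha_x}\gamma_x^{T(s)}\,ds .
\]
Then $|\Gamma_x|\le C\alpha_x^{9/10}$. Fix $\eta_*>0$ so small that $T(\eta_*)\ge4$ and that $|\Gamma_x|\le\frac12$ for $\alpha_x\le\eta_*$.

\begin{definition}
A profile is \emph{admissible} if $0<\alpha\le\eta_*$ and $\alpha_x\le2\alpha_y$ whenever $x\sim y$. For such a profile and $\theta\in[0,1]$ let
\[
\PP^\theta_\alpha=\prod_x(1-\theta\Gamma_x)\;\PP,\qquad \PP_\alpha=\PP_\alpha^1 .
\]
The expectations are denoted by $\EE_\alpha^\theta$ and $\EE_\alpha$. Under them, $G$ and $S$ are always formed with the profile $\alpha$.
\end{definition}

These are probability measures. The off-diagonal entries keep their Gaussian law. Given them, the diagonal entries are independent, with densities $(1-\theta\Gamma_x)\rho$. We record three consequences.
\begin{itemize}
\item The law has finite range of dependence, and its local marginals depend only on the local values of $\alpha$.
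\item Changing boundedly many entries changes $d\PP_\alpha^\theta/d\PP$ by a bounded factor.
\item By \eqref{schur}, $\EE^\theta_\alpha\im G_{xx}\le C$.
\end{itemize}

All errors will be measured by the local Dirichlet energy
\[
\Dd_x(f)=\sum_{y\in\Nn_x}\big(\EE_\alpha^\theta\,\Mm_y(f)+|f_y-f_x|^2\big).
\]
By admissibility,
\begin{equation}\label{sumD}
\sum_x\alpha_x\Dd_x(f)\le C\big(\EE^\theta_\alpha\Qq(f)+\|\alpha\|_\infty\|\nabla f\|^2\big).
\end{equation}

Truncating the Cauchy tails matters only if $G_{xx}$ is very small. The next lemma says that such configurations carry a small share of the Dirichlet energy.

\begin{lemma}\label{l:weight}
For admissible $\alpha$, $\theta\in[0,1]$ and $s\ge1$,
\[
\EE_\alpha^\theta\big[\Mm_x(f)\,;\,|G_{xx}|<1/s\big]\le Cs^{-1/4}\,\Dd_x(f).
\]
\end{lemma}

\begin{proof}
We may assume that $s$ is large. Let $Y_y=G\delta_y$, and use the seminorm $\|\varphi\|_*^2=\sum_w\alpha_w|f_w-f_x|^2|\varphi_w|^2$. Then $\|Y_x\|_*^2=\Mm_x$ and
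\[
\|Y_y\|_*^2\le2\Mm_y+2|f_y-f_x|^2\im G_{yy}.
\]
Hence $\EE^\theta_\alpha\|Y_y\|_*^2\le C\Dd_x$ for $y\in\Nn_x$.

\emph{Large entries.} Suppose that row $y$ of $H$, with $y\in\Nn_x$, has norm in $(\lambda,2\lambda]$, where $\lambda\ge1$. Let $D$ equal $1/(2\lambda)$ at $y$ and $1$ elsewhere, and put $H'=DHD$. Row $y$ of $H'$ has norm at most one. With $G'=(H'-i\alpha)^{-1}$, the matrix $\tilde G=DG'D$ is the resolvent of $H$ with $\alpha_y$ replaced by $4\lambda^2\alpha_y$. Thus
\[
Y_x=\tilde Y_x-i(4\lambda^2-1)\alpha_yG_{xy}\,\tilde Y_y .
\]
We have $\alpha_y|G_{xy}|\le\sqrt2$, and $|\tilde G|\le|G'|$ entrywise. It follows that
\[
\|Y_x\|_*^2\le C\lambda^4\big(\|Y_x'\|_*^2+\|Y'_y\|_*^2\big).
\]
Change variables from $H$ to $H'$. The Jacobian is at most $(2\lambda)^{k+2}$, and the density at $H$ is at most $Ce^{-c\lambda^2}$ times the density at $H'$. This event therefore contributes at most $C\lambda^{k+6}e^{-c\lambda^2}\Dd_x$. Summing over dyadic $\lambda$, we may assume from now on that all rows indexed by $\Nn_x$ have norm at most $s^{1/4}$.

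\emph{Bounded entries.} We have $(v-i\alpha_x)G_{xx}+\sum_{y\sim x}H_{xy}G_{yx}=1$. So $|G_{xx}|<1/s$ forces $|G_{xy}|\ge cs^{-1/4}$ for some $y\sim x$. Fix such a $y$ and all entries except $t=H_{yy}$, and let
\[
Z=\{t:\ |t|\le s^{1/4},\ |G_{xx}(t)|<1/s,\ |G_{xy}(t)|\ge cs^{-1/4}\}.
\]
The resolvent identity reads
\begin{equation}\label{rk1}
Y_x(t)=Y_x(t')+(t'-t)\,G_{xy}(t)\,Y_y(t').
\end{equation}
Its component at $x$ shows that $Z$ has diameter at most $Cs^{-1/2}$.

If $Z$ is not empty, then $t\mapsto G_{xx}(t)$ is a M\"obius map with derivative $-G_{xy}(t)^2$. The part of a circle inside a disc of radius $1/s$ has length at most $2\pi/s$, so
\[
\int_Z|G_{xy}(t)|^2dt\le2\pi/s .
\]
Let $J\supset Z$ be an interval of length $s^{-1/4}$. Square \eqref{rk1}, integrate over $t\in Z$ and average over $t'\in J$. This gives
\[
\int_Z\|Y_x\|_*^2\,dt\le Cs^{-1/4}\int_J\big(\|Y_x\|_*^2+\|Y_y\|_*^2\big)\,dt .
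\]
The conditional density of $t$ varies by a bounded factor on $J$, because $|t|\,|J|\le2$ there. Integrating over the other entries finishes the proof.
\end{proof}

\subsection{The averaging formula}

\begin{definition}
Let $\Phi$ be a smooth real function of $S$, and let $f$ be real or vector-valued. We say that $\Phi$ is \emph{controlled by $f$ at $x$}, with constant $C_\Phi$, if
\[
|\Phi(u)-\Phi(u')|\le C_\Phi\,e(f)\,|g(u)-g(u')|\qquad(\im u,\ \im u'<0)
\]
for all values of the other entries and all positive values of the other absorptions.
\end{definition}

Recall that $|g(u)-g(u')|=|u-u'|\,|g(u)|\,|g(u')|$. In particular, a controlled function satisfies $|\partial_{\alpha_x}\Phi|\le C_\Phi\Mm_x(f)$. By Proposition~\ref{p:id}, $\Qq(f)$ is controlled by $f$ at every site.

Let $\EE^x$ denote the expectation for $\PP^\theta_\alpha$ with the factor $1-\theta\Gamma_x$ omitted.

\begin{lemma}\label{l:replace}
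Let $\alpha$ be admissible, let $\Phi$ be controlled by $f$ at $x$, and let $T\ge T(\alpha_x)$. Then
\[
\Big|\EE^x\big[\gamma_x^T\Phi\big]-\EE^x\!\int\Phi\,\Lambda\rho\,dv\Big|
\le CC_\Phi\big(\alpha_x^{9/10}T^{k/2+3}+T^{-1/10}\big)\Dd_x(f).
\]
\end{lemma}

\begin{proof}
Take $C_\Phi=1$. We display the dependence on $(\bfh,v,\alpha_x)$, and we write $\EE'$ for the Gaussian integral over the entries outside row $x$. The weight $\Pi(\bfh)=\prod_{y\ne x}(1-\theta\Gamma_y)$ does not depend on $v$. By admissibility, $\Pi(\bfh')/\Pi(\bfh)=1+O(\alpha_x^{9/10})$ for all $\bfh,\bfh'$.

A change of variables and \eqref{gauge} give
\begin{equation}\label{key}
\EE^x\big[\gamma_x^T\Phi\big]=\EE'\!\iint p(\bfh)\,\nu_T(v)\,\Phi(\bfh,v,T\alpha_x)\,\Pi(\bfh/\sqrt T)\,dv\,d\bfh .
\end{equation}
We shall replace $T\alpha_x$ by $\alpha_x$, then $\Pi(\bfh/\sqrt T)$ by $\Pi(\bfh)$, and finally $\nu_T$ by $\Lambda\rho$.

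Put $z=\zeta+i\alpha_x$ and $g_v=(v-z)^{-1}$. Then
\[
\Mm_x(\bfh/\sqrt T,v/T,\alpha_x)=\frac{Te}{|v-\zeta-iT\alpha_x|^2}\ge\frac{e\,|g_v|^2}{T}.
\]
The same change of variables and \eqref{pscale} therefore yield
\[
V:=\EE^x\int_{-T}^Te\,|g_v|^2\,dv\le CT^{k/2+2}\,\EE^\theta_\alpha\Mm_x .
\]
The first replacement changes $\Phi$ by at most $T\alpha_xe|g_v|^2$, so it costs $CT\alpha_xV$. For the second, $\int\nu_T=0$ gives
\begin{align*}
\Big|\int\nu_T\Phi\,dv\Big|&\le\frac12\int_{-1}^1\!\int|\nu_T(v)|\,e\,|v-v'|\,|g_v||g_{v'}|\,dv\,dv'\\
&\le CT\int_{-T}^Te\,|g_v|^2dv ,
\end{align*}
so it costs $C\alpha_x^{9/10}TV$. These two costs give the first error term.

For the third replacement, write
\[
\int(\Lambda\rho-\nu_T)\Phi\,dv=\frac12\int_{|v|>T}\Lambda\rho(v)\int_{-1}^1\big(\Phi(v)-\Phi(v')\big)\,dv'\,dv .
\]
Let $\overline\Mm=\int_{-1}^1e|g_{v'}|^2dv'$. Since $|g_{v'}|\le(1+|z|)|g_{v'}|^2$ for $|v'|\le1$, this expression is bounded by
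\[
C\,\overline\Mm\,(1+|z|)\int_{|v|>T}\frac{dv}{|v|\,|v-z|}
\le C\,\overline\Mm\Big(T^{-1/2}+1_{\{|z|>\sqrt T\}}\log\frac{|z|}{\alpha_x}\Big).
\]
Here we used $\im z\ge\alpha_x$. We have $\EE^x\overline\Mm\le C\Dd_x$. If $|z|>s\ge2$, then $|g_{v'}|<2/s$ on $[-1,1]$, so Lemma~\ref{l:weight} gives
\[
\EE^x\big[\overline\Mm\,;\,|z|>s\big]\le Cs^{-1/4}\Dd_x .
\]
Summing over dyadic $s\ge\sqrt T$ bounds the cost by $CT^{-1/8}\log(T/\alpha_x)\,\Dd_x$. As $\log(1/\alpha_x)\le C\log T$, the lemma follows.
\end{proof}

Two admissible profiles $\alpha^1\le\alpha^0$ will always be joined by the admissible path
\[
\alpha(t)=\min\big(\alpha^0,\max(\alpha^1,e^{-t})\big).
\]
A site is \emph{active} if $\alpha_x^1<\alpha_x^0$. The \emph{loss} along the path is
\[
\Jj(f)=\sum_x\int\EE_\alpha\Bb_x(f)\,|d\alpha_x|\ \ge0 .
\]

\begin{proposition}\label{p:flow}
Let $\alpha$ and $\alpha^1\le\alpha^0$ be admissible profiles, all bounded by $\eta$.
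\begin{enumerate}[{\rm(i)}]
\item $\EE_\alpha\Qq(f)\le C\|\nabla f\|^2$.
\item If $\Phi$ is controlled by $f$ at all active sites, then
\[
\EE_{\alpha^1}\Phi-\EE_{\alpha^0}\Phi=\sum_x\int\EE_{\alpha(t)}[\Ll_x\Phi]\,|d\alpha_x(t)|+O\big(C_\Phi\,\eta^c\|\nabla f\|^2\big).
\]
\item $\EE_{\alpha^1}\Qq(f)+\Jj(f)\le\EE_{\alpha^0}\Qq(f)+C\eta^c\|\nabla f\|^2$.
\item Under the Gaussian law, with the profile $\alpha$,
\[
\EE\,\Qq(f)\le C\big(\EE_\alpha\Qq(f)+\eta\|\nabla f\|^2\big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Differentiate both $\Phi$ and the law. Lemma~\ref{l:replace} and $a(k/2+3)=\frac1{10}$ give
\[
-\partial_{\alpha_x}\EE_\alpha\Phi=\EE^x\big[\gamma_x^{T(\alpha_x)}\Phi\big]-\EE_\alpha\big[\partial_{\alpha_x}\Phi\big]
=\EE^x[\Ll_x\Phi]+O\big(C_\Phi\,\alpha_x^c\,\Dd_x\big).
\]
Since $\Ll_x\Phi$ does not depend on $v$, its expectations under $\EE^x$ and $\EE_\alpha$ agree. A coordinate that is moving at time $t$ satisfies $\alpha_x=-\dot\alpha_x=e^{-t}$. By \eqref{sumD},
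\begin{equation}\label{ode}
\frac{d}{dt}\EE_\alpha\Phi=\sum_x|\dot\alpha_x|\,\EE_\alpha[\Ll_x\Phi]+O\Big(C_\Phi e^{-ct}\big(\EE_\alpha\Qq(f)+\|\nabla f\|^2\big)\Big).
\end{equation}

For a constant profile $\eta$ one has
\begin{equation}\label{triv}
\Qq(f)=\eta^2\|G[H,f]G\|_2^2\le\eta^{-2}\|[H,f]\|_2^2 .
\end{equation}
Start from the constant profile $\eta_*$ and take $\Phi=\Qq(f)$, for which $\Ll_x\Phi\le0$. Gronwall's inequality gives (i).

Inserting (i) in \eqref{ode} and integrating over $t\ge\log(1/\eta)$ gives (ii). Part (iii) follows from (ii), \eqref{LQ} and $1-\Gamma_x\le\frac32$.

For (iv), note that
\[
\Big|\int\Qq\,\Lambda\rho\,dv\Big|=\Big|\Ll_x\Qq+\int\rho\,\partial_{\alpha_x}\Qq\,dv\Big|\le C\int\rho\,\Mm_x\,dv .
\]
By Lemma~\ref{l:replace},
\begin{align*}
\Big|\frac d{d\theta}\EE_\alpha^\theta\Qq\Big|
&\le\sum_x\int_0^{\alpha_x}\big|\EE^x[\gamma_x^{T(s)}\Qq]\big|\,ds\\
&\le C\sum_x\Dd_x\int_0^{\alpha_x}\big(1+\alpha_x^{9/10}s^{-1/10}\big)\,ds\le C\sum_x\alpha_x\Dd_x .
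\end{align*}
Now use \eqref{sumD} and Gronwall's inequality from $\theta=1$ to $\theta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Take the constant profile $\eta$ and the triangle wave $f^{(i)}(x)=\dist(x_i,L\Z)$. Then $\EE\,\Qq(f^{(i)})\le CL^d$. This follows from Proposition~\ref{p:flow}~(i) and (iv) if $\eta\le\eta_*$, and from \eqref{triv} otherwise.

For a fixed displacement, the average of $(f^{(i)}_y-f^{(i)}_x)^2$ over translations tends to $(y_i-x_i)^2$ as $L\to\infty$. Translation invariance, strong resolvent convergence and Fatou's lemma finish the proof.
\end{proof}

\section{Vanishing of the conductivity in dimension two}\label{s:van}

From now on $d=2$. For the constant profile $\eta$, let $G^{[x]}$ be the resolvent of the system restricted to $x+\B_{\eta^{-2}}$. Define
\[
Z_x^{(i)}=\eta^2\sum_y(y_i-x_i)^2|G^{[x]}_{xy}|^2\le\eta^{-4},\qquad
\sigma_i(\eta)=\sum_{x\in\B_0}\EE_\eta Z_x^{(i)} .
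\]
The \emph{conductivity} $\sigma_i(\eta)$ does not depend on $L$ once $L\ge\eta^{-3}$.

Let $L$ be comparable to $\eta^{-300}$, and let $\eta^{100}\le\eta_1\le\eta$. Lemma~\ref{l:local} gives
\begin{equation}\label{sigQ}
L^{-2}\,\EE_{\eta_1}\Qq(f^{(i)})=(1+O(\eta))\,\sigma_i(\eta_1)+O(\eta).
\end{equation}
Indeed, only a fraction $O(\eta^{100})$ of the sites lies within distance $\eta_1^{-2}$ of a kink of $f^{(i)}$.

By Proposition~\ref{p:flow}, $\sigma_i$ is bounded and $\sigma_i(\eta_1)\le\sigma_i(\eta)+C\eta^c$. Iteration extends this inequality to all $\eta_1\le\eta$. Hence $\sigma_i(\eta)$ has a limit as $\eta\to0$.

\begin{proposition}\label{p:van}
$\lim_{\eta\to0}\sigma_i(\eta)=0$ for $i=1,2$.
\end{proposition}

\begin{proof}
Let $i=1$, and suppose that the limit exceeds $\varepsilon\in(0,1)$. We show that $\sigma_1$ then drops by a fixed amount between $\eta$ and $\eta'=\eta^{100}$, which is a contradiction. Below, $o(1)$ refers to $\eta\to0$. The constants $c_1,c_2,\dots$ are positive and independent of $\eta$.

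\emph{Step 1: profiles and test functions.} Let $M\ge100$ be an integer to be fixed. Put $r=\lceil\eta^{-10}\rceil$ and $R=M^2r$, and work on the torus of side $10R$. We remove the absorption in three stages, given by the sets
\begin{gather*}
U_3=\{|x|\ge R\},\qquad U_2=U_3\cup\B_r,\\
U_1=U_2\cup\{Mr\le|x|\le2Mr\}
\end{gather*}
and the admissible profiles
\[
\alpha^j_x=\max\big(\eta',\ \eta\,2^{-\dist(x,U_j)/W}\big),\qquad j=1,2,3 .
\]
Note that $\alpha^j=\eta'$ at distance more than $C\log(1/\eta)$ from $U_j$. We use three functions.
\begin{itemize}
\item The function $f$ equals $x_1/r$ on $\B_{2R}$ and is $C/r$-Lipschitz. Thus $\|\nabla f\|^2\le CM^4$.
\item The function $f_0$ equals $f$ on $\B_{2r}$, vanishes outside $\B_{3r}$, and is $C/r$-Lipschitz. Thus $\|\nabla f_0\|^2\le C$.
\item The function $\psi$ equals $1$ for $Mr/2\le|x|\le3Mr$ and vanishes on
\[
\mathcal R=\B_{2r}\cup\{|x|\ge R/2\}.
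\]
In between it is affine in $\log|x|$. Because $d=2$, we have $\|\nabla\psi\|^2\le C/\log M$.
\end{itemize}

Let $B$ be the compression of $S$ to $\mathcal R$, and put
\begin{gather*}
\delta=\Tr(1-B^*B)=\sum_{x\in\mathcal R,\,y\notin\mathcal R}|S_{xy}|^2,\\
F=\det B\cdot\Tr\big(\adj(B)\,[f,B]\,\adj(B)\,[f_0,B]\big).
\end{gather*}
Since $B$ is a contraction, $\|\adj B\|\le1$. Therefore
\begin{equation}\label{Fbd}
|F|\le2\,|\det B|\,\big(\Qq(f)+\Qq(f_0)\big).
\end{equation}
If $\delta\le\frac12$, then $|\det B|^2\ge1-\delta$ and $\|B^{-1}-B^*\|_2\le2\delta$, and
\begin{equation}\label{Fform}
F=(\det B)^3\,\Tr\big([B^{-1},f]\,[f_0,B]\big).
\end{equation}

\emph{Step 2: $F$ is not small for the profile $\alpha^1$.} By finite range of dependence, the variance of $r^{-2}\sum_{x\in\B_{r/2}}Z_x^{(1)}$ is $O(\eta^{-12}r^{-2})=o(1)$. Its mean is $\sigma_1(\eta)+o(1)$. Let $B_0$ be the compression of $S$ to $\B_{2r}$. Lemma~\ref{l:local} shows that, with probability $1-o(1)$,
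\[
\|[f,B_0]\|_2^2\ge\varepsilon .
\]
The absorbing ring in $U_1$ separates the two components of $\mathcal R$. So the same lemma shows that $B$ is block diagonal up to $O(\eta^\infty)$, again with probability $1-o(1)$.

Every site outside $\mathcal R$ has $\psi=1$ or $\alpha^1=\eta'$. Hence
\[
\delta\le4\Qq(\psi)+4\eta'\sum_y\im G_{yy}.
\]
By Proposition~\ref{p:flow}~(i) and Markov's inequality, there is $C_0$ independent of $M$ such that, for small $\eta$,
\[
\delta\le C_0/\log M,\qquad \Qq(f)+\Qq(f_0)\le C_0M^4
\]
hold with probability at least $\frac34$. Fix $M$ so that $C_0/\log M\le\sqrt\varepsilon/16$.

On the intersection of these events, the trace in \eqref{Fform} equals $\Tr([B_0^{-1},f][f,B_0])+o(1)$. Now $[B_0^*,f]=[f,B_0]^*$ and $|f|\le2$ on $\B_{2r}$. The modulus of the trace is therefore at least
\[
\|[f,B_0]\|_2^2-8\delta\,\|[f,B_0]\|_2-o(1)\ge\varepsilon/3 ,
\]
and so $|F|\ge\varepsilon/4$.

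Put $A=C_0M^4+\log(4/\varepsilon)$. Choose a smooth, convex, nondecreasing, $1$-Lipschitz function $\vartheta$ that vanishes on $(-\infty,-A-2]$ and satisfies $\vartheta(-A)\ge1$. Define
\[
\Theta=\vartheta\big(\log|F|-\Qq(f)-\Qq(f_0)\big).
\]
This is a smooth function of $S$, and $0\le\Theta\le A+2$ by \eqref{Fbd}. We have shown that $\EE_{\alpha^1}\Theta\ge\frac12$ for small $\eta$.

\emph{Step 3: removing the ring.} Let $x$ be active on the path from $\alpha^1$ to $\alpha^2$. Then $x\notin\mathcal R$ and $\psi_x=1$. By \eqref{schur},
\[
B=B^{(x)}+2ig\,\xi\xi^\top,\qquad\xi=1_{\mathcal R}\sqrt\alpha\,q .
\]
Thus $F$ is holomorphic in $u$. By Proposition~\ref{p:id}, $\Theta$ is subharmonic in $u$.

We claim that $\Theta$ is controlled at $x$ by $(f,f_0,\psi)$, with a constant depending only on $A$. Where $\Theta>0$, \eqref{Fbd} shows that $|F|$ and $|\det B|$ are bounded below, and that $\|B^{-1}\|$, $\Qq(f)$ and $\Qq(f_0)$ are bounded above. Moreover,
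\[
\|\xi\|^2\le e(\psi),\qquad\|[f,\xi\xi^\top]\|_2\le2\sqrt{e(\psi)\,e(f)},
\]
and likewise for $f_0$. Differentiating
\[
F=(\det B)^3\,\Tr\big(B^{-1}[f,B]B^{-1}[f_0,B]\big)
\]
gives $|\partial_gF|\le C(A)\,(e(f)+e(f_0)+e(\psi))$ on this set. The range of $g$ is convex, so the claim follows.

Proposition~\ref{p:flow}~(ii) now gives $\EE_{\alpha^2}\Theta\ge\frac12-o(1)$. Hence
\[
\PP_{\alpha^2}\big(|F|\ge e^{-A-2}\big)\ge c_1 .
\]
For the profile $\alpha^2$, all sites outside $\mathcal R$ have absorption $\eta'$. Thus
\[
\sum_{y\notin\mathcal R}\ \sum_{x\ne y}|S_{xy}|^2\le4\eta'\sum_y\im G_{yy}\longrightarrow0\quad\text{in probability}.
\]
The Dirichlet energies are bounded in mean. So, up to errors tending to zero in probability, we may replace $B^{-1}$ by $B^*$ in \eqref{Fform}, and then $B$ by $S$ inside the trace. This gives $|F|-4|\Qq(f,f_0)|\to0$ in probability. Consequently,
\begin{equation}\label{start3}
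\EE_{\alpha^2}\Phi\ge c_2,\qquad\text{where}\quad\Phi=\sqrt{1+\Qq(f,f_0)^2}-1 .
\end{equation}

\emph{Step 4: removing the core.} By polarization of \eqref{id}, $\Qq(f,f_0)$ is a harmonic function of $g$ minus $2b(f)b(f_0)|g|^2$. The function $t\mapsto\sqrt{1+t^2}$ is convex and $1$-Lipschitz. Hence $\Phi$ is controlled by $(f,f_0)$, and $\Phi+2|b(f)b(f_0)|\,|g|^2$ is subharmonic. By \eqref{LQ},
\[
\Ll_x\Phi\ge-2\int\rho\,\sqrt{\Bb_x(f)\Bb_x(f_0)}\,dv .
\]
Apply Proposition~\ref{p:flow}~(ii) and the Cauchy--Schwarz inequality to the path from $\alpha^2$ to $\alpha^3$:
\[
\EE_{\alpha^2}\Phi\le\EE_{\alpha^3}\Phi+C\sqrt{\Jj(f)\,\Jj(f_0)}+o(1).
\]
Since $\alpha^3=\eta'$ on the support of $f_0$, we have $\EE_{\alpha^3}\Phi\le CM^2\eta'r^2=o(1)$. Parts (i) and (iii) of the proposition give $\Jj(f_0)\le C$. By \eqref{start3},
\begin{equation}\label{loss}
\Jj(f)\ge c_3 .
\end{equation}

\emph{Step 5: tiling.} Take $L\in10R\,\mathbb N$ comparable to $\eta^{-300}$, and extend the three profiles periodically to $\G_L$. Apply Proposition~\ref{p:flow}~(iii) to $f^{(1)}$ along the four paths
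\[
\eta\to\alpha^1\to\alpha^2\to\alpha^3\to\eta' .
\]
All losses are nonnegative.

Consider a tile of side $10R$ that contains no kink of $f^{(1)}$. On its copy of $\B_{2R}$, the function $f^{(1)}$ equals $\pm rf$ up to a constant. On its copy of $\B_{3R}$, the entries have the same law as on the small torus. Lemma~\ref{l:local}, applied to the frame $R\le|x|\le2R$, and \eqref{loss} show that this tile contributes at least $c_3r^2-o(1)$ to the loss on the third path.

There are $(1-o(1))(L/10R)^2$ such tiles. By \eqref{sigQ},
\[
\sigma_1(\eta')\le\sigma_1(\eta)-\frac{c_3}{100M^4}+o(1),
\]
which is the desired contradiction.
\end{proof}

\section{From small conductivity to localization}\label{s:loc}

In this section $\EE$ refers to the Gaussian law. Let $K\ge1$ be a constant to be chosen, and put
\[
\ell_j=10^j,\qquad\eta_j=K/\ell_j,\qquad Q_j=\B_{2\ell_j},
\]
where $j$ is large depending on $K$. Let $d_j(x)$ be the distance from $x$ to $\{\ell_j\le|y|\le3\ell_j\}$. The $j$-th ring is the profile
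\[
\beta_j(x)=\eta_j\,2^{-d_j(x)/W}\,1_{\{d_j(x)\le\ell_j/4\}} .
\]
Let $G_j$ be the resolvent on $Q_j$ with the profile $\beta_j$. For a site $o\in\B_0$, the flux from $o$ into this ring is
\[
X_j=\|\sqrt{\beta_j}\,G_j\delta_o\|^2=\im (G_j)_{oo}.
\]

We first estimate the transmission between consecutive rings. On the torus of side $\lceil\eta_j^{-3}\rceil$, let $\alpha^\circ$ equal $\eta_j$ for $|x|\le\ell_j$, equal $\eta_{j+1}$ for $|x|\ge\ell_{j+1}$, and equal $\beta_j+\beta_{j+1}$ in between. Let $G^\circ$ be the corresponding resolvent, and put
\[
\tau_j=\big\|1_{\{|x|\ge7\ell_j\}}\sqrt{\alpha^\circ}\,G^\circ\sqrt{\alpha^\circ}\,1_{\{|x|\le4\ell_j\}}\big\|_2 .
\]

\begin{lemma}\label{l:tau}
For fixed $K$, we have $\EE\,\tau_j^2\to0$ as $j\to\infty$.
\end{lemma}

\begin{proof}
Write $\eta=\eta_j$. Let $f$ be a $C/\ell_j$-Lipschitz function that equals $1$ for $|x|\le4\ell_j$ and $0$ for $|x|\ge7\ell_j$. Since $d=2$, we have $\sum_x|f_{x+w}-f_x|^2\le C|w|^2$ for every translation $w$. Translation invariance, Lemma~\ref{l:local} and Proposition~\ref{p:van} give
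\[
\EE_\eta\Qq(f)\le C\big(\sigma_1(\eta)+\sigma_2(\eta)\big)+o(1)=o(1).
\]

The profile $\alpha=\max(\alpha^\circ,\eta^{100})\le\eta$ is admissible for large $j$. By Proposition~\ref{p:flow}~(iii) and (iv), $\EE\,\Qq(f)=o(1)$ for this profile. This proves the lemma with $\alpha$ in place of $\alpha^\circ$.

Finally, the resolvent identity and \eqref{ward} give
\[
\big\|\sqrt{\alpha^\circ}(G-G^\circ)\sqrt{\alpha^\circ}\big\|_2^2
\le\big\|\sqrt{\alpha-\alpha^\circ}\,G^\circ\sqrt{\alpha^\circ}\big\|_2^2
\le\eta^{100}\sum_x\im G^\circ_{xx},
\]
and the mean of the right side is $O(\eta^{94})$.
\end{proof}

\begin{proposition}\label{p:power}
Let $s=1/24$. There are arbitrarily large $j$ such that
\[
\EE\,\big|(H|_{Q_j})^{-1}_{oy}\big|^s\le\ell_j^{-4}
\]
for all $o\in\B_0$ and all $y\in Q_j$ with $|y|\ge\ell_j$.
\end{proposition}

\begin{proof}
\emph{Cutoffs.} By Lemma~\ref{l:cutoff} there are random functions $0\le\chi_j\le1$, equal to $1$ for $|x|\le1.1\ell_j$ and to $0$ for $|x|\ge1.9\ell_j$, such that
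\[
\|[H,\chi_j]\|\le\lambda_j\eta_j,\qquad\EE\lambda_j^m\le C_mK^{-m}\quad(m>0).
\]
Both $\chi_j$ and $\lambda_j$ depend only on the off-diagonal entries in $\ell_j\le|x|\le2\ell_j$.

\emph{The intermediate system.} Let $\tilde G$ be the resolvent on $Q_{j+1}$ with the profile $\beta_j+\beta_{j+1}$. Put
\[
t_0=\sqrt{\beta_{j+1}}\,\tilde G\delta_o,\qquad t_1=\sqrt{\beta_j}\,\tilde G\delta_o,\qquad t_2=\sqrt{\beta_{j+1}}\,\tilde G\sqrt{\beta_j} .
\]
Lemma~\ref{l:compare}, with the cutoff $\chi_j$, gives
\begin{equation}\label{t01}
\|t_0\|\le\lambda_j\sqrt{X_j},\qquad\|t_1\|\le(1+\lambda_j)\sqrt{X_j}.
\end{equation}

Realize $\tau_j$ on a torus that shares with $H$ the entries in $\ell_j\le|x|\le2\ell_{j+1}$ and is otherwise independent of $H$. We apply Lemma~\ref{l:compare} twice. With sources in $\{|x|\le4\ell_j\}$ and the cutoff $\chi_{j+1}$, we restrict that torus to $Q_{j+1}$. After transposing, we use sources in $\{|x|\ge7\ell_j\}$ and the cutoff $1-\chi_j$ to replace its interior by that of the intermediate system. The result is
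\begin{equation}\label{t2}
\|t_2\|_2\le(1+\lambda_j)(1+\lambda_{j+1})\,\tau_j .
\end{equation}

\emph{Removing a ring.} For $|w|\le1$ let $H_w=H+w\beta_j$ and $z=(w+i)/(w-i)$. The matrix $\tilde S=1+2i\sqrt{\beta_j}\,\tilde G\sqrt{\beta_j}$ is a contraction. The resolvent identity gives
\begin{gather*}
\sqrt{X_{j+1}(H_w)}=\big\|t_0+2iz\,t_2(1-z\tilde S)^{-1}t_1\big\|,\\
\sqrt{X_j(H)}\le2\sqrt{X_j(H_w)} .
\end{gather*}
If $X_j=0$, then $X_{j+1}=0$, and we read their ratio as zero. Define
\[
Y=\big(\sqrt{X_{j+1}/X_j}-2\lambda_j\big)_+ .
\]
The shift by $w\beta_j$ does not change $\lambda_j$, so
\[
Y(H_w)\le4\,\|t_2(1-z\tilde S)^{-1}t_1\|\big/\sqrt{X_j(H)} .
\]
By Lemma~\ref{l:weak}, \eqref{t01} and \eqref{t2},
\[
\int_{-1}^1Y(H_w)^{1/2}\,dw\le C(1+\lambda_j)(1+\lambda_{j+1})^{1/2}\,\tau_j^{1/2}.
\]

Let $\Ff_j$ be generated by the entries in $\B_{\ell_j/2}$. The right side is independent of $\Ff_j$, and its mean tends to zero by Lemma~\ref{l:tau}. The shift leaves the entries in $\B_{\ell_j/2}$ unchanged. Moreover $\sum_x\beta_j(x)^2\le CK^2$, again because $d=2$. The Gaussian density ratio and the Cauchy--Schwarz inequality therefore give
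\[
\EE[Y^{1/4}\,|\,\Ff_j]\le e^{CK^2}\,\EE[Y(H_w)^{1/2}\,|\,\Ff_j]^{1/2}\qquad(|w|\le1).
\]
Averaging over $w$, we conclude that
\[
\EE\big[(X_{j+1}/X_j)^{1/8}\,\big|\,\Ff_j\big]\le CK^{-1/4}+e^{CK^2}o(1)\qquad(j\to\infty).
\]
Choose first $K$ and then $j_0$ so that the right side is at most $10^{-36}$ for $j\ge j_0$.

\emph{Iteration.} The ratio $X_{j+1}/X_j$ is $\Ff_{j+2}$-measurable, and $\EE X_{j_0}\le C$. Write $X_j$ as the product of $X_{j_0}$, the ratios with even index, and the ratios with odd index. H\"older's inequality and successive conditioning give
\[
\EE X_j^{1/24}\le C(j_0)\,\ell_j^{-12}.
\]

Finally, $G^Q=(H|_{Q_j})^{-1}$ satisfies $G^Q=G_j-iG_j\beta_jG^Q$. For $|y|\ge\ell_j$ this implies
\[
|G^Q_{oy}|\le\sqrt{X_j}\,\Big(\eta_j^{-1/2}+\sum_{y'}|G^Q_{y'y}|\Big).
\]
By the Cauchy--Schwarz inequality and \eqref{apriori}, $\EE|G^Q_{oy}|^s\le C(j_0)\,\ell_j^{-5}$.
\end{proof}

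\begin{proof}[Proof of Theorem~\ref{T1}]
We follow the finite-volume argument of \cite{ASFH}, and give the details because the hopping is unbounded. Let $s=1/24$ and $G=H^{-1}$ on a large torus.

\emph{Exponential decay of fractional moments.} Take $\ell=\ell_j$ from Proposition~\ref{p:power}. Let $Q=x+\B_{2\ell}$ and $Q^+=x+\B_{2\ell+2W}$. Denote by $G^Q$ and $G^c$ the resolvents on $Q$ and on the complement of $Q^+$. For $|x-y|>3\ell$,
\[
G_{xy}=\sum G^Q_{xu}\,H_{uu'}\,G_{u'w'}\,H_{w'w}\,G^c_{wy},
\]
where $uu'$ runs over the edges leaving $Q$ and $w'w$ over the edges leaving $Q^+$. Both $u'$ and $w'$ lie in $Q^+\setminus Q$. Averaging over their diagonal entries removes the middle factor, by \eqref{apriori}. The other four factors are independent, so
\begin{equation}\label{step}
\EE|G_{xy}|^s\le C\ell^2\,\max_u\EE|G^Q_{xu}|^s\,\max_w\EE|G^c_{wy}|^s .
\end{equation}

Next,
\[
G^c_{wy}=G_{wy}+\sum_{x''\notin Q^+,\ x'\in Q^+}G^c_{wx''}\,H_{x''x'}\,G_{x'y}.
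\]
In a given term, condition on all entries except $H_{ww}$, $H_{x''x''}$ and $H_{x''x'}$. Then $G_{x'y}$ is a ratio of polynomials of degree at most four in these Gaussian variables. The Cauchy--Schwarz inequality, \eqref{apriori} and \eqref{reverse} give
\[
\EE|G^c_{wx''}H_{x''x'}G_{x'y}|^s\le C\,\EE|G_{x'y}|^s .
\]
Combining this with \eqref{step},
\[
\EE|G_{xy}|^s\le\Big(C\ell^3\max_u\EE|G^Q_{xu}|^s\Big)\max_{|x'-x|\le3\ell}\EE|G_{x'y}|^s .
\]

For a suitable $\ell$ the bracket is less than $\frac12$. It is continuous in the energy, because \eqref{apriori} gives uniform integrability. So it stays below $\frac12$ in a neighborhood of $E$. We iterate the inequality and cover the closure of $I$ by finitely many such neighborhoods. Restoring the energy in the notation, we obtain
\begin{equation}\label{fm}
\EE\,\big|(H_L-E)^{-1}_{xy}\big|^s\le Ce^{-c|x-y|},
\end{equation}
uniformly in $E\in I$ and $L$.

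\emph{Spectral measures.} We argue as in \cite{Ai}. On $\G_L$ and for $y\ne x$, the rational function $\phi(E)=G_{xy}/G_{xx}$ does not depend on $H_{xx}$. The integral of $\mu_{xx}$ over $H_{xx}\in\R$ is Lebesgue measure \cite{AW}. Hence $\mu_{xx}$ almost surely gives no weight to the spectrum of $H^{(x)}$, and then $\mu_{xy}=\phi\,\mu_{xx}$.

Since $\int\phi^2d\mu_{xx}\le1$, H\"older's inequality and spectral averaging give
\begin{align*}
\big(\EE|\mu_{xy}|(I)\big)^{2-s/2}&\le\EE\int_I|\phi|^{s/2}\,d\mu_{xx}\\
&\le C\int_I\big(\EE|G_{xy}|^s\big)^{1/2}\big(\EE|G_{xx}|^{-s}\big)^{1/2}\,dE .
\end{align*}
The last factor is bounded, by \eqref{schur} and \eqref{apriori}. Thus \eqref{fm} proves \eqref{main} for $H_L$. For open $I$, the total variation is lower semicontinuous under strong resolvent convergence. This gives \eqref{main} on $\G$.

Almost surely, then, $|\mu_{xy}|(I)$ decays exponentially in $y$ for every $x$ and every bounded $I$. By the RAGE theorem \cite{AW}, the spectrum is pure point. For each eigenvalue $E\in I$, the vectors $1_{\{E\}}(H)\delta_x$ span the eigenspace, and their entries are bounded by $|\mu_{xy}|(I)$. Orthonormalizing them gives the required basis.
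\end{proof}

\appendix
\section{Some resolvent facts}

We use two standard estimates. The first is the a priori bound of Aizenman and Molchanov \cite{AM,AW}. For any finite restriction of $H$, any real energy and $0<s<1$,
\begin{equation}\label{apriori}
\EE\big[\,|G_{xy}|^s\ \big|\ \text{all entries except }H_{xx},H_{yy}\big]\le C_s .
\end{equation}

The second concerns a nonzero polynomial $P$ of degree at most four in Gaussian variables. All its $L^m$ norms, $1\le m<\infty$, are comparable. By Carbery and Wright \cite{CW}, it also satisfies $\PP(|P|\le t\|P\|_{L^2})\le Ct^{1/4}$. For two such polynomials and $s=1/24$ it follows that
\begin{equation}\label{reverse}
\big(\EE|P_1/P_2|^{2s}\big)^{1/2}\le C\big(\|P_1\|_{L^2}/\|P_2\|_{L^2}\big)^s\le C\,\EE|P_1/P_2|^s .
\end{equation}

\begin{lemma}\label{l:local}
Consider two systems with at most $\eta^{-1000}$ sites and with profiles in $[\eta^{100},1]$. Suppose that their entries and profiles agree on a cube. Suppose also that this cube contains a square frame of width at least $\eta^{-2}/2$ that surrounds $x$, and that on the frame the profile equals $\eta$ and the off-diagonal entries are bounded by $\eta^{-1/2}$. Then the two vectors $G\delta_x$ differ by $O(\eta^\infty)$, and both are $O(\eta^\infty)$ beyond the middle of the frame.
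\end{lemma}

\begin{proof}
Center the frame at the origin. Let $\varphi=G\delta_x$ and $m(\ell)=\sum_{|y|>\ell}\alpha_y|\varphi_y|^2$. Multiply the equation for $\varphi$ by $\bar\varphi$, sum over $|y|>\ell$ and take imaginary parts. For $\ell$ in the frame, at distance more than $W$ from its edges, this gives
\begin{align*}
m(\ell+W)\le m(\ell)&=\im\sum_{|y'|\le\ell<|y|}\bar\varphi_yH_{yy'}\varphi_{y'}\\
&\le C\eta^{-3/2}\big(m(\ell-W)-m(\ell+W)\big).
\end{align*}
Hence $m$ drops by a factor $\exp(-c\eta^{-1/2})$ across the inner quarter of the frame.

Let $\chi$ be the indicator function of the cube bounded by the middle of the frame, and let $G'$ be the other resolvent. Then $G'\delta_x=\chi\varphi-G'[H,\chi]\varphi$, and $\|G'\|\le\eta^{-100}$.
\end{proof}

Under all our laws, the condition on the off-diagonal entries fails with probability $O(\eta^\infty)$. For the functions $f$ that we use, $\Mm_x(f)$ and $\Bb_x(f)$ are bounded and Lipschitz in $G\delta_x$, with constants polynomial in $1/\eta$. Their expectations in the two systems therefore differ by $O(\eta^\infty)$ as well.

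\begin{lemma}\label{l:compare}
Let two finite systems $(H_1,\alpha_1)$ and $(H_2,\alpha_2)$ agree on the support of a real function $\chi$ and on its neighbors. Let the set $U$ contain the endpoints of all edges on which $\chi$ is not constant. Assume that $\alpha_1=\alpha_2=\eta$ on $U$ and that $\|[H_1,\chi]\|\le\lambda\eta$. If $\chi\varphi=\varphi$, then
\[
\big\|\sqrt{\alpha_2}\,(G_2-\chi G_1)\varphi\big\|\le\lambda\,\big\|1_U\sqrt{\alpha_1}\,G_1\varphi\big\| .
\]
\end{lemma}

\begin{proof}
We have $(G_2-\chi G_1)\varphi=-G_21_U[H_1,\chi]1_UG_1\varphi$, and $\|\sqrt{\alpha_2}\,G_21_U\|\le\eta^{-1/2}$.
\end{proof}

\begin{lemma}\label{l:cutoff}
For large $\ell$ there is a function $0\le\chi\le1$, equal to $1$ for $|x|\le1.1\ell$ and to $0$ for $|x|\ge1.9\ell$, such that
\[
\EE\,\|[H,\chi]\|^m\le C_m\ell^{-m}\qquad\text{for all }m>0 .
\]
It depends only on the off-diagonal entries in $\ell\le|x|\le2\ell$.
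\end{lemma}

\begin{proof}
Give the edge $xy$ the length $(1+|H_{xy}|)^{-1}$, and let $d_H(x)$ be the resulting distance from $\B_{1.1\ell}$. Put
\[
d_*=\min\Big(\ell,\ \inf_{|x|\ge1.9\ell}d_H(x)\Big),\qquad\chi=(1-d_H/d_*)_+ .
\]
Then $\|[H,\chi]\|\le k/d_*$.

A crossing path has $j\ge c\ell$ edges, and there are at most $C\ell k^j$ self-avoiding crossing paths with $j$ edges. The probability that at least half the edges of a given one satisfy $|H_{xy}|>t$ is at most $(4\max_{x\sim y}\PP(|H_{xy}|>t))^{j/2}$. Taking $t$ to be a large constant, we get $d_*\ge c\ell$ outside an event of probability $Ce^{-c\ell}$. On that event we use $d_*\ge c\ell/(1+\max|H_{xy}|)$, where the maximum is over the annulus.
\end{proof}

The last lemma is a simple case of the dimension-free bounds in \cite{AENSS,OAI}.

\begin{lemma}\label{l:weak}
For a contraction $B$, a vector $\varphi$ and a matrix $A$,
\[
\int_{|z|=1}\|A(1-zB)^{-1}\varphi\|^{1/2}\,|dz|\le C\big(\|A\|_2\,\|\varphi\|\big)^{1/2},
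\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
The function $F(z)=\langle\varphi,(1-zB)^{-1}\varphi\rangle$ has nonnegative real part in the unit disc. Thus $|F|^{1/2}\le\sqrt2\,\re F^{1/2}$. The mean value property and Fatou's lemma give $\int|F|^{1/2}|dz|\le C\|\varphi\|$.

By polarization and scaling,
\[
\int_{|z|=1}|\langle\varphi',(1-zB)^{-1}\varphi\rangle|^{1/2}\,|dz|\le C\big(\|\varphi'\|\,\|\varphi\|\big)^{1/2}.
\]
Take $\varphi'=A^*\omega$ with a standard complex Gaussian vector $\omega$, and average over $\omega$.
\end{proof}

\end{document}
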